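\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rm}[Thm]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Li}{\mathsf{L}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Mob}{\text{\rm M\"ob}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\Var}{\operatorname{Var}}

\title{Malliavin's Canonic Diffusion:\\ Cameron--Martin Group and Limiting Lamination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Malliavin's canonic diffusion is the Brownian motion of the Weil--Petersson metric on circle homeomorphisms modulo M\"obius transformations. We determine its Cameron--Martin group. Its law at a positive time is quasi-invariant under every Weil--Petersson homeomorphism, and every other homeomorphism sends it to a singular measure. We show that, as time tends to infinity, the diffusion converges to a M\"obius invariant random measured lamination, whose law obeys the same dichotomy. We also obtain explicit bounds on all moments of the densities, and a logarithmic Sobolev inequality.
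\end{abstract}

\section{Introduction}

A.A.~Kirillov and D.V.~Yuriev~\cite{KY} used conformal welding to pass from diffeomorphisms of the circle to univalent functions, and from there to an infinite-dimensional Grassmannian. P.~Malliavin~\cite{Ma} brought probability into this picture by constructing the Brownian motion of the M\"obius invariant $H^{3/2}$ metric on vector fields. This {\it canonic diffusion} is the solution of
\begin{equation}\label{SDE}
\dd g_t(\theta)=\sum_{n=2}^{\infty}\sqrt{\frac{2}{n^3-n}}
\big\{\cos(ng_t(\theta))\,\dd x_n(t)+\sin(ng_t(\theta))\,\dd y_n(t)\big\},
\qquad g_0(\theta)=\theta,
\end{equation}
where the $x_n$, $y_n$ are independent real Brownian motions. It leaves the diffeomorphism group at once and moves among H\"older homeomorphisms~\cite{AR,Fang}. H.~Airault, P.~Malliavin and A.~Thalmaier~\cite{AMT1,AMT2} solved the welding problem for $g_t$, so that it also defines a random univalent function. T.~Amaba and R.~Friedrich~\cite{AF} lifted controlled Loewner--Kufarev equations to the Grassmannian through their Grunsky coefficients. They proposed to study the canonic diffusion in that setting, as an infinite-dimensional counterpart of Euclidean Brownian motion.

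We answer two basic questions which this analogy raises. Which translations preserve the null sets of the law of $g_t$? And where does $g_t$ go as $t\to\infty$?

Let $\Homeo$ be the group of orientation-preserving homeomorphisms of $S^1$, and $\Mob$ its M\"obius subgroup. For $\varphi\in\Homeo$, let $\nu_t^\varphi$ be the law of the class of $g_t\circ\varphi$ in $\Mob\backslash\Homeo$. Thus $\nu_t^\varphi$ is the translate by $\varphi$ of the {\it heat kernel measure} $\nu_t:=\nu_t^{\mathrm{id}}$. Let $\WP$ be the Weil--Petersson group and $d_{\WP}$ its distance (see Section~\ref{sec:WP}). Put
\[
\sigma(t):=\tfrac{6}{13}\big(1-\ee^{-13t/6}\big),\qquad \sigma(\infty):=\tfrac{6}{13}.
\]

\begin{Thm}[see Theorems~\ref{equiv} and~\ref{sing}]\label{main}
Let $t>0$ and $\varphi\in\Homeo$. If $\varphi\in\WP$, then $\nu_t^\varphi$ and $\nu_t$ are equivalent, and
\begin{equation}\label{Lq}
\int\Big(\frac{\dd\nu_t^\varphi}{\dd\nu_t}\Big)^{q}\dd\nu_t
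\leqslant\exp\Big(\frac{q(q-1)}{2\sigma(t)}\,d_{\WP}(\mathrm{id},\varphi)^2\Big),\qquad q>1.
\end{equation}
If $\varphi\notin\WP$, then $\nu_t^\varphi$ and $\nu_t$ are mutually singular.
\end{Thm}

No regularity of $\varphi$ is assumed. In the language of the Grassmannian, the admissible translations are exactly the quasisymmetric homeomorphisms whose Grunsky operator is Hilbert--Schmidt (Corollary~\ref{Grunsky}).

To describe the behaviour at infinity we follow F.~Bonahon~\cite{Bo} and represent a homeomorphism $g$ by the pull-back $g^*\Li$ of the Liouville measure on the geodesics of the disc.

\begin{Thm}[see Theorems~\ref{lam}, \ref{equiv} and~\ref{sing}]\label{main2}
Almost surely, $\ee^{-t}g_t^*\Li$ converges as $t\to\infty$ to a measured geodesic lamination $\Lambda_\infty$, all of whose complementary regions are ideal triangles. The law of $\Lambda_\infty$ is M\"obius invariant, and $\E[\Lambda_\infty]=\Li$. Theorem~\ref{main} remains true for $t=\infty$, where $\nu_\infty^\varphi$ is the law of $\varphi^*\Lambda_\infty$.
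\end{Thm}

So the space of measured laminations of the disc carries a harmonic measure which is quasi-invariant under all smooth diffeomorphisms. The harmonic measures seen from two starting points are equivalent if these differ by an element of $\WP$, and singular otherwise.

The closest earlier work is that of H.~Airault and P.~Malliavin~\cite{AM}, who studied quasi-invariance of these Brownian measures through the Riemannian geometry of the diffeomorphism group. We claim no priority for quasi-invariance under smooth maps at finite times. To our knowledge, the identification of the Cameron--Martin group, the bound~\eqref{Lq} and Theorem~\ref{main2} are new. For loop groups, quasi-invariance of heat kernel measures is due to B.K.~Driver~\cite{Dr}, and the logarithmic Sobolev inequality to B.K.~Driver and T.~Lohrenz~\cite{DL}. For a different family of measures on $\Homeo$, the weldings of SLE loops, Cameron--Martin type theorems were obtained by S.~Fan and J.~Sung~\cite{FS}, G.~Baverez and A.~Jego~\cite{BJ}, and S.~Fan~\cite{Fan}. Those measures can be described by Gaussian multiplicative chaos, and no such description is known for $\nu_t$. A finite-dimensional relative of Theorem~\ref{main2} is the convergence of random walks to the Thurston boundary, due to V.A.~Kaimanovich and H.~Masur~\cite{KM}.

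Our method is to follow finitely many points. Modulo $\Mob$, their motion is an elliptic diffusion on a complete manifold, and it has two exact properties. First, logarithms of cross-ratios are eigenfunctions of the generator. This gives the lamination and, with a decorrelation estimate, the singularity. The second property gives the equivalence.

\begin{Thm}[see Theorem~\ref{Bochner} and Corollary~\ref{LSI}]
For every $N\geqslant4$, the $N$-point motion modulo $\Mob$ has Bakry--\'Emery curvature at least $-13/6$. Consequently $\nu_t$ satisfies a logarithmic Sobolev inequality for the Weil--Petersson gradient, for each $t<\infty$.
\end{Thm}

The number $13/6=26/12$ is the one which appears in the Ricci tensor computed by M.J.~Bowick and S.G.~Rajeev~\cite{BR}; see also L.A.~Takhtajan and L.-P.~Teo~\cite{TT}. We prove the finite-dimensional inequality directly. The passage from uniform Harnack inequalities in finite dimensions to quasi-invariance follows an idea of B.K.~Driver and M.~Gordina~\cite{DG}.

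The paper is organised as follows. In Section~\ref{sec:diff} we fix the setting and study the $N$-point motions. In Section~\ref{sec:curr} we embed the diffusion into the space of geodesic currents and prove Theorems~\ref{main} and~\ref{main2}. Appendix~\ref{app} contains the proofs of Theorem~\ref{Bochner} and of Propositions~\ref{cov} and~\ref{crit}.

\section{The canonic diffusion}\label{sec:diff}

Throughout, $\theta\in\R/2\pi\mathbb{Z}$ is identified with $z=\ee^{\ii\theta}\in S^1$, and $|I|$ is the length of an interval $I\subset\R$.

\subsection{Definition of the flow}

We use the following facts from~\cite{Ma,AR,Fang}, where time is normalised differently by a constant factor. Equation~\eqref{SDE} has a unique solution, which is a continuous process in $\Homeo$. It is the limit in law, as $r\uparrow1$, of the flows of diffeomorphisms obtained by multiplying the $n$th term of~\eqref{SDE} by $r^n$. For these flows the It\^o and Stratonovich equations coincide.

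Put $\gamma_n:=1/(|n|^3-|n|)$ for $|n|\geqslant2$, and $\gamma_0=\gamma_{\pm1}:=0$. By partial fractions, the covariance of the driving vector field is
\begin{equation}\label{K}
K(\theta):=\sum_{n\in\mathbb{Z}}\gamma_n\ee^{\ii n\theta}
=\frac12+|1-z|^2\Big(\log|1-z|-\frac34\Big).
\end{equation}
We equip $\Mob\backslash\Homeo$ with the $\sigma$-algebra generated by the cross-ratios of the images of quadruples of points.

\subsection{The Weil--Petersson group}\label{sec:WP}

\begin{Def}
A homeomorphism $\varphi\in\Homeo$ belongs to $\WP$ if it extends to a quasiconformal self-map of the disc whose Beltrami coefficient is square integrable for the hyperbolic area.
\end{Def}

We recall the following from~\cite{Cui,TT}. The set $\WP$ is a group containing the smooth diffeomorphisms. The quotient $\Mob\backslash\WP$ is a connected Hilbert manifold, with a right-invariant Riemannian metric which we normalise by
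\[
\|v\|^2=\sum_{|n|\geqslant2}\big(|n|^3-|n|\big)|v_n|^2,\qquad v(\theta)=\sum_n v_n\ee^{\ii n\theta}.
\]
If a smooth path in this manifold is represented by homeomorphisms $\varphi_\tau$ fixing three given points, then $\tau\mapsto\varphi_\tau(\theta)$ is $C^1$ for each $\theta$. The speed of the path is $\|v_\tau\|$, where $\partial_\tau\varphi_\tau=v_\tau\circ\varphi_\tau$. The Riemannian distance is denoted by $d_{\WP}$.

\subsection{Cross-ratios along the canonic diffusion}

Let $N\geqslant4$, and let $\theta_1,\dots,\theta_N$ be distinct points in anti-clockwise order. Their images under $g_t$ form a diffusion whose generator and carr\'e du champ are
\[
\cL F=\frac12\sum_{a,b}K(\theta_a-\theta_b)F_{ab},\qquad
\Gamma(F,G)=\sum_{a,b}K(\theta_a-\theta_b)F_aG_b .
\]
Here subscripts denote partial derivatives, and we write $\Gamma(F):=\Gamma(F,F)$.

Let $M_N$ be the space of such configurations modulo $\Mob$. Functions on $M_N$ are regarded as M\"obius invariant functions of $(\theta_1,\dots,\theta_N)$. For real $F\in C^\infty(M_N)$ put
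\[
\widehat F_n:=\sum_aF_a\ee^{\ii n\theta_a},\qquad
\widehat F_{k,l}:=\sum_{a,b}F_{ab}\ee^{\ii k\theta_a+\ii l\theta_b}.
\]
Then $\Gamma(F)=\sum_n\gamma_n|\widehat F_n|^2$, which is the squared norm of the Weil--Petersson gradient. The invariance of $F$, and its derivative along $\sum_a\ee^{\ii k\theta_a}\partial_a$, give
\begin{equation}\label{inv}
\widehat F_l=0,\qquad \widehat F_{k,l}=-\ii l\widehat F_{k+l}\qquad\text{for } |l|\leqslant1,\ k\in\mathbb{Z}.
\end{equation}

For four points in anti-clockwise order we set
\[
\ell:=\log\frac{|z_1-z_3||z_2-z_4|}{|z_1-z_2||z_3-z_4|},\qquad
\ell^\perp:=\log\frac{|z_1-z_3||z_2-z_4|}{|z_2-z_3||z_1-z_4|},\qquad s:=\ell-\ell^\perp,
\]
and call $s$ their {\it shear}. If a M\"obius map sends the points to $x_1<x_2<x_3$ and $\infty$, then
\[
s=\log\frac{x_3-x_2}{x_2-x_1},\qquad \ee^{-\ell}=\frac{x_2-x_1}{x_3-x_1},\qquad \ee^{-\ell}+\ee^{-\ell^\perp}=1 .
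\]
In particular $\min(\ell,\ell^\perp)\leqslant\log2$ and $\ell+\ell^\perp\leqslant|s|+2\log2$. The shears of $(z_a,z_{a+1},z_{a+2},z_N)$, $1\leqslant a\leqslant N-3$, are global coordinates which identify $M_N$ with $\R^{N-3}$.

\begin{Prop}\label{basic}\quad
\begin{itemize}
\item[$(i)$] We have $\cL\ell=\ell$ and $\cL s=s$.
\item[$(ii)$] For $F,G\in C^\infty(M_N)$, the function $\Gamma(F,G)$ is M\"obius invariant. If a M\"obius map sends the points to $x_1,\dots,x_N\in\R\cup\{\infty\}$, then
\begin{equation}\label{line}
\Gamma(F,G)=\sum_{a\neq b}\frac{\partial F}{\partial x_a}\frac{\partial G}{\partial x_b}(x_a-x_b)^2\log|x_a-x_b|,
\end{equation}
where a point at infinity is omitted from the sum.
\item[$(iii)$] We have $\Gamma(s)\leqslant2|s|+7$ and $\Gamma(\ell)\leqslant4\ell$.
\item[$(iv)$] The operator $\cL$ descends to a smooth elliptic operator on $M_N$. The Riemannian metric on $M_N$ defined by $|\nabla F|^2=\Gamma(F)$ is complete.
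\end{itemize}
\end{Prop}

\begin{proof}
(i) For $a\ne b$ we have $\cL f(\theta_a-\theta_b)=\big((K(0)-K)f''\big)(\theta_a-\theta_b)$. If $f=\log|1-z|$, then $f''=-|1-z|^{-2}$. Hence $\cL\log|z_a-z_b|=\log|z_a-z_b|-3/4$ by~\eqref{K}, and the constants cancel in a cross-ratio.

(ii) By~\eqref{inv}, $\sum_bG_b=0$ and $\sum_bG_b|z-z_b|^2=0$ for all $z\in S^1$, and likewise for $F$. Thus
\[
\Gamma(F,G)=\sum_{a\neq b}F_aG_b|z_a-z_b|^2\log|z_a-z_b| .
\]
Let $m$ be a M\"obius map of the circle onto itself or onto the line. It leaves $F_aG_b|z_a-z_b|^2$ unchanged, and adds $\frac12\log|m'(z_a)|+\frac12\log|m'(z_b)|$ to the logarithm. The added terms sum to zero. This proves the invariance, and~\eqref{line} when all points are finite.

Now let $x_a\to\infty$, so that $\partial F/\partial x_a=O(x_a^{-2})$. As $\sum_b(x_a-x_b)^2\partial G/\partial x_b=0$, we may replace $\log|x_a-x_b|$ by $\log|1-x_b/x_a|$ in the sum over $b$. That sum is therefore $O(|x_a|)$, and the terms involving $x_a$ vanish in the limit.

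(iii) Take the points $0,\xi,1,\infty$, and put $\eta:=1-\xi$. Then $\xi=\ee^{-\ell}$, $\eta=\ee^{-\ell^\perp}$, and~\eqref{line} gives
\[
\Gamma(s)=\frac{2\ell}{1-\ee^{-\ell}}+\frac{2\ell^\perp}{1-\ee^{-\ell^\perp}}\leqslant4+2\ell+2\ell^\perp\leqslant2|s|+7 .
\]
Since $\dd\ell/\dd s=\eta$, we get $\Gamma(\ell)=2\eta\ell+2\eta^2\xi^{-1}\log(1/\eta)$. This is at most $4\ell$, because $\eta\log(1/\eta)\leqslant\xi$ and $\eta\leqslant\ell$.

(iv) The operator descends by (i), (ii) and the chain rule in the shear coordinates. If $\Gamma(F)=0$ at a point, then all $\widehat F_n$ vanish there, so $\dd F=0$. This is ellipticity. By (iii), $\sqrt{2|s|+7}$ is $1$-Lipschitz for every shear $s$, so bounded sets are relatively compact.
\end{proof}

By uniqueness for the martingale problem, the $N$-point motion modulo $\Mob$ is the diffusion on $M_N$ generated by $\cL$. It does not explode, since the $g_t$ are homeomorphisms. In particular $\nu_t^{m\circ\varphi}=\nu_t^{\varphi}$ for $m\in\Mob$, and $\nu_t$ is M\"obius invariant.

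\begin{Prop}\label{mart}
Let $\ell_t$ and $s_t$ be the values of $\ell$ and $s$ at the image under $g_t$ of a fixed quadruple. Then $\ee^{-t}\ell_t$ and $\ee^{-t}s_t$ are martingales. For every $k\geqslant1$, their $L^k$ norms are at most $C_k(1+|s_0|)$, uniformly in $t$, and
\begin{equation}\label{var}
\Var\big(\ee^{-t}s_t\big)\leqslant8(|s_0|+2).
\end{equation}
If $s'$ is the shear of a second quadruple, then
\begin{equation}\label{covformula}
\operatorname{Cov}\big(\ee^{-t}s_t,\ee^{-t}s'_t\big)=\int_0^t\ee^{-2u}\,\E\big[\Gamma(s,s')_u\big]\dd u .
\end{equation}
Both formulas extend to the limits at $t=\infty$.
\end{Prop}

\begin{proof}
By Proposition~\ref{basic}, $X_t:=\ee^{-t}\ell_t$ is a positive local martingale with $\dd\langle X\rangle_t\leqslant4\ee^{-t}X_t\,\dd t$. After localisation, It\^o's formula gives $\E X_t\leqslant\ell_0$ and, for integers $k\geqslant2$,
\[
\E X_t^k\leqslant\ell_0^k+2k(k-1)\int_0^t\ee^{-u}\,\E X_u^{k-1}\dd u .
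\]
By induction $\|X_t\|_k\leqslant C_k(1+\ell_0)$. Moreover $\E\langle X\rangle_\infty\leqslant4\ell_0$, so $X$ is a martingale and $\Var X_t\leqslant4\ell_0$. The same holds for $\ell^\perp$, by a cyclic relabelling of the points. Taking the difference proves~\eqref{var}. The right-hand side of~\eqref{covformula} is the expected bracket of the two martingales.
\end{proof}

\subsection{Curvature of the $N$-point motions}

\begin{Thm}\label{Bochner}
For all $N\geqslant4$ and all real $F\in C^\infty(M_N)$,
\[
\Gamma_2(F):=\cL\Gamma(F)-2\Gamma(F,\cL F)\geqslant-\tfrac{13}{6}\,\Gamma(F).
\]
\end{Thm}

The proof is given in Appendix~\ref{app:Bochner}. We combine it with the following known result, whose first inequality is due to F.-Y.~Wang and whose second goes back to D.~Bakry and M.~\'Emery.

\begin{Thm}[{\cite{BE,Wa1}; see \cite[Section~2.3]{Wa2}}]\label{Wang}
Let $M$ be a connected complete Riemannian manifold with distance $d$. Let $P_t$ be the diffusion semigroup of $\cL=\frac12(\Delta+Z)$, where $Z$ is a smooth vector field. Suppose that $\operatorname{Ric}-\nabla Z\geqslant-\varkappa$ with $\varkappa>0$, or equivalently that $\cL|\nabla F|^2-2\langle\nabla F,\nabla\cL F\rangle\geqslant-\varkappa|\nabla F|^2$ for all smooth $F$. Then, for $p>1$ and bounded measurable $f\geqslant0$,
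\[
\big(P_tf(y)\big)^p\leqslant P_t(f^p)(x)\exp\Big(\frac{p\,\varkappa\, d(x,y)^2}{2(p-1)(1-\ee^{-\varkappa t})}\Big).
\]
For bounded smooth $F$ with bounded gradient,
\[
P_t\big(F^2\log F^2\big)-P_t\big(F^2\big)\log P_t\big(F^2\big)\leqslant\frac{2(\ee^{\varkappa t}-1)}{\varkappa}P_t\big(|\nabla F|^2\big).
\]
\end{Thm}

By Proposition~\ref{basic}(iv) and Theorem~\ref{Bochner}, this applies to every $M_N$ with $\varkappa=13/6$.

\begin{Cor}\label{LSI}
Let $0<t<\infty$, and let $F$ be a bounded smooth function of finitely many cross-ratios, with $\Gamma(F)$ bounded and $\int F^2\dd\nu_t=1$. Then
\[
\int F^2\log F^2\,\dd\nu_t\leqslant\tfrac{12}{13}\big(\ee^{13t/6}-1\big)\int\Gamma(F)\,\dd\nu_t .
\]
\end{Cor}

\section{The canonic diffusion in the space of geodesic currents}\label{sec:curr}

\subsection{The limiting lamination}

Let $\mathcal{G}$ be the space of geodesics of the disc, that is, of unordered pairs of distinct points of $S^1$.

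\begin{Def}[cf.~\cite{Bo}]
A {\it geodesic current} is a Radon measure on $\mathcal{G}$. It is a {\it measured lamination} if no two geodesics in its support cross. The {\it Liouville current} is $\dd\Li=\dd\theta\,\dd\theta'/|z-z'|^2$. For $\varphi\in\Homeo$ and a current $\Lambda$, we set $(\varphi^*\Lambda)(B):=\Lambda(\varphi B)$.
\end{Def}

Currents form a Polish space for the vague topology. The current $\Li$ is M\"obius invariant, and equals $\dd x\,\dd y/(x-y)^2$ on the line. A quadruple in anti-clockwise order defines two {\it boxes} of geodesics,
\[
B=[z_2,z_3]\times[z_4,z_1],\qquad B^\perp=[z_1,z_2]\times[z_3,z_4],
\]
with $\Li(B)=\ell$ and $\Li(B^\perp)=\ell^\perp$. Hence $g^*\Li$ and the class of $g$ in $\Mob\backslash\Homeo$ determine each other measurably. We put
\[
\Lambda_t:=\ee^{-t}g_t^*\Li,
\]
and from now on we identify $\nu_t^\varphi$ with the law of $\varphi^*\Lambda_t=\ee^{-t}(g_t\circ\varphi)^*\Li$.

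\begin{Thm}\label{lam}
Almost surely, $\Lambda_t$ converges vaguely to a measured lamination $\Lambda_\infty$ whose complementary regions are ideal triangles. Its law is M\"obius invariant and $\E[\Lambda_\infty]=\Li$. For each fixed box $B$, we have $\Lambda_t(B)\to\Lambda_\infty(B)$ almost surely and in every $L^k$.
\end{Thm}

\begin{proof}
Fix a countable dense set $D\subset S^1$. By Proposition~\ref{mart}, almost surely $\Lambda_t(B)$ converges for all boxes with corners in $D$. The boundaries of boxes are $\Lambda_t$-null. Off these boundaries, each $f\in C_c(\mathcal{G})$ is a uniform limit of step functions built on such boxes and supported in a fixed compact set. So $\Lambda_t$ has a vague limit $\Lambda_\infty$, whose law inherits the M\"obius invariance. Since $\E[\Lambda_t]=\Li$ and $\int f\dd\Lambda_t$ is bounded in $L^2$, we get $\E[\Lambda_\infty]=\Li$. In particular $\Lambda_\infty(\partial B)=0$ almost surely for each box $B$, which gives the last assertion.

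Two crossing geodesics lie in the interiors of $B$ and $B^\perp$, respectively, for some quadruple in $D$. As $\min(\Lambda_t(B),\Lambda_t(B^\perp))\leqslant\ee^{-t}\log2$, they cannot both belong to the support of $\Lambda_\infty$.

For a fixed quadruple, $s_t$ is an elliptic diffusion on $M_4=\R$, so it leaves each interval $(-R,R)$ in finite time. By the strong Markov property, \eqref{var} and Chebyshev's inequality,
\[
\mathbb{P}\big(\lim\ee^{-t}s_t=0\big)\leqslant8(R+2)/R^2\qquad\text{for all } R>|s_0| .
\]
So almost surely $\Lambda_\infty(B)\neq\Lambda_\infty(B^\perp)$ for every quadruple in $D$.

A complementary region which is not a triangle contains the interior of an ideal quadrilateral. Choose a point of $D$ in each of the four open arcs between its vertices. Every geodesic in the resulting boxes $B$, $B^\perp$ crosses a diagonal of the quadrilateral. Both boxes therefore have mass zero, which is a contradiction.
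\end{proof}

We let $\nu_\infty^\varphi$ be the law of $\varphi^*\Lambda_\infty=\lim\varphi^*\Lambda_t$, and put $\nu_\infty:=\nu_\infty^{\mathrm{id}}$.

\subsection{Action of the Weil--Petersson group}

\begin{Thm}\label{equiv}
Let $0<t\leqslant\infty$ and $\varphi\in\WP$. Then $\nu_t^\varphi$ and $\nu_t$ are equivalent, and~\eqref{Lq} holds.
\end{Thm}

\begin{proof}
Put $d:=d_{\WP}(\mathrm{id},\varphi)$, and fix $\theta_1,\dots,\theta_N$. Along a path $\varphi_\tau$ as in Section~\ref{sec:WP}, every $F\in C^\infty(M_N)$ satisfies
\[
\Big|\frac{\dd}{\dd\tau}F\big(\varphi_\tau(\theta_1),\dots,\varphi_\tau(\theta_N)\big)\Big|
=\Big|\sum_{|n|\geqslant2}(v_\tau)_n\widehat F_n\Big|\leqslant\|v_\tau\|\,\Gamma(F)^{1/2}.
\]
Hence the classes of $(\theta_a)$ and $(\varphi(\theta_a))$ are at distance at most $d$ in $M_N$. For $t<\infty$, Theorems~\ref{Bochner} and~\ref{Wang} give
\begin{equation}\label{Harnack}
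\int f\,\dd\nu_t^\varphi\leqslant\|f\|_{L^p(\nu_t)}\exp\Big(\frac{d^2}{2(p-1)\sigma(t)}\Big)
\end{equation}
for every bounded measurable $f\geqslant0$ which depends on finitely many cross-ratios. Such functions are dense among the non-negative elements of $L^p(\nu_t+\nu_t^\varphi)$, so~\eqref{Harnack} holds for all bounded measurable $f\geqslant0$.

For bounded continuous $f\geqslant0$ on the space of currents we may let $t\to\infty$, by Theorem~\ref{lam}. These functions are again dense, so~\eqref{Harnack} also holds in full for $t=\infty$.

Taking indicator functions shows that $\nu_t^\varphi\ll\nu_t$. Duality with $q=p/(p-1)$ gives~\eqref{Lq}. Exchanging the two starting points gives $\nu_t\ll\nu_t^\varphi$.
\end{proof}

\subsection{Action of the remaining homeomorphisms}

We now identify the circle with $\R\cup\{\infty\}$. Each class in $\Mob\backslash\Homeo$ contains an increasing homeomorphism $h$ of $\R$, unique up to affine maps. Let
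\[
\cD:=\big\{[(k-1)2^{-j},(k+1)2^{-j}]\colon j,k\in\mathbb{Z}\big\}.
\]
For $I\in\cD$ with left and right halves $I^-$ and $I^+$, put
\[
s_I(h):=\log\frac{|hI^+|}{|hI^-|}.
\]
This is the shear of the image of the quadruple formed by the endpoints of $I^\pm$ and $\infty$. Let $B_I$, $B_I^\perp$ be the boxes of this quadruple, and define
\[
S_I(\Lambda):=\Lambda(B_I)-\Lambda\big(B_I^\perp\big).
\]
Let $\varphi$ be an increasing homeomorphism of $\R$, and let $h_t$ represent the class of $g_t\circ\varphi$. Then $S_I(\varphi^*\Lambda_t)=\ee^{-t}s_I(h_t)$. By Proposition~\ref{mart} and Theorem~\ref{lam},
\begin{equation}\label{mean}
\int S_I\,\dd\nu_t^\varphi=s_I(\varphi),\qquad\int S_I\,\dd\nu_t=0,\qquad0<t\leqslant\infty .
\end{equation}
We need one probabilistic and one deterministic estimate. They are proved in Appendices~\ref{app:cov} and~\ref{app:crit}.

\begin{Prop}\label{cov}
If $\sup_I|s_I(\varphi)|<\infty$, then the matrix
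\[
Q_{IJ}:=\int_0^\infty\ee^{-2u}\,\E\big|\Gamma(s_I,s_J)(h_u)\big|\,\dd u,\qquad I,J\in\cD,
\]
defines a bounded operator on $\ell^2(\cD)$.
\end{Prop}

\begin{Prop}\label{crit}
If $\sum_{I\in\cD}s_I(\varphi)^2<\infty$, then $\varphi\in\WP$.
\end{Prop}

Proposition~\ref{crit} is a discrete relative of the criteria for the Weil--Petersson class in~\cite{Bi,SWW,WHS}.

\begin{Thm}\label{sing}
Let $0<t\leqslant\infty$ and $\varphi\in\Homeo\setminus\WP$. Then $\nu_t^\varphi$ and $\nu_t$ are mutually singular.
\end{Thm}

\begin{proof}
Replacing $\varphi$ by $m\circ\varphi$ with $m\in\Mob$, we may assume that $\varphi$ fixes $\infty$. By Chebyshev's inequality, it suffices to find a sequence of random variables whose means under the two measures differ by $D_n\to\infty$, and whose variances under both are $o(D_n^2)$.

Suppose first that $|s_{I_n}(\varphi)|\to\infty$ for some $I_n\in\cD$. Then the variables $S_{I_n}$ have this property, by~\eqref{mean} and~\eqref{var}.

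Otherwise Proposition~\ref{cov} applies both to $\varphi$ and to the identity. By~\eqref{covformula}, the variance of $\sum_Ia_IS_I$ under either measure is at most $C\sum_Ia_I^2$, for every finitely supported $(a_I)$. By Proposition~\ref{crit}, $(s_I(\varphi))\notin\ell^2(\cD)$. So there are finitely supported unit vectors $(a_I)$ for which the difference of the means, $\sum_Ia_Is_I(\varphi)$, is arbitrarily large.
\end{proof}

This completes the proof of Theorems~\ref{main} and~\ref{main2}.

\subsection{Grunsky coefficients and two-sided translations}

Let $\varphi$ be quasisymmetric, and let $f$ be the univalent function on the disc given by its conformal welding. The Grunsky coefficients, which describe the point of the Grassmannian attached to $f$ in~\cite{KY,AF}, are defined by
\[
\log\frac{f(z)-f(\zeta)}{z-\zeta}=-\sum_{m,n\geqslant0}b_{-m,-n}z^m\zeta^n .
\]
By~\cite{TT}, $\varphi\in\WP$ if and only if the matrix $(\sqrt{mn}\,b_{-m,-n})_{m,n\geqslant1}$ is Hilbert--Schmidt. We thus obtain

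\begin{Cor}\label{Grunsky}
For $0<t\leqslant\infty$, the measure $\nu_t$ is quasi-invariant under $\varphi$ if and only if $\varphi$ is quasisymmetric and $\sum_{m,n\geqslant1}mn|b_{-m,-n}|^2<\infty$.
\end{Cor}

The dichotomy also lifts to the group, where it holds on both sides.

\begin{Cor}
Let $0<t<\infty$, and let $m\in\Mob$ be independent of $g_t$, with law equivalent to the Haar measure. Let $\widetilde\nu_t$ be the law of $m\circ g_t$ on $\Homeo$. Its left and right translates by $\varphi$ are equivalent to $\widetilde\nu_t$ if $\varphi\in\WP$, and singular to $\widetilde\nu_t$ otherwise.
\end{Cor}

\begin{proof}
Normalisation at three points identifies $\Homeo$ with $\Mob\times(\Mob\backslash\Homeo)$. The law of $m\circ g_t\circ\varphi$ is then equivalent to the product of the Haar measure and $\nu_t^\varphi$. This settles right translations. It also shows that $\widetilde\nu_t$ is equivalent to the law of $m\circ g_t\circ m'$, where $m'$ is an independent copy of $m$.

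The inverse of a smooth driftless Stratonovich flow at time $t$ is obtained by reversing the noise~\cite{Ku}, so it has the same law as the flow. Letting $r\uparrow1$ in the regularised flows, we see that $g_t^{-1}$ and $g_t$ have the same law. Hence inversion preserves the class of $\widetilde\nu_t$. It exchanges left translation by $\varphi$ with right translation by $\varphi^{-1}$.
\end{proof}

\begin{Rm}\quad
\begin{itemize}
\item[(a)] At $t=\infty$ the density is a Poisson kernel, which recovers the starting point:
\[
\varphi^*\Li=\int\Lambda\,\frac{\dd\nu_\infty^\varphi}{\dd\nu_\infty}(\Lambda)\,\nu_\infty(\dd\Lambda),\qquad\varphi\in\WP .
\]
We do not know whether $\Lambda_\infty$ generates the whole tail $\sigma$-algebra of the diffusion on $\Mob\backslash\Homeo$.
\item[(b)] Equation~\eqref{SDE} has no noise in the three M\"obius directions. We have not studied the conditional law of the M\"obius component of $g_t$ itself, which is a hypo-elliptic problem.
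\end{itemize}
\end{Rm}

\appendix
\section{Appendix}\label{app}

\subsection{Proof of Theorem~\ref{Bochner}}\label{app:Bochner}

By~\eqref{K}, the function $K$ is $C^1$ and smooth off $0$, with $K'(0)=0$ and $K''\in L^2$. The coefficients $K^{ab}:=K(\theta_a-\theta_b)$ are smooth on the configuration space, since $K^{aa}$ is constant. The third derivatives of $F$ cancel in $\Gamma_2(F)$. Summing over repeated indices, we have
\[
\Gamma_2(F)=K^{ab}K^{cd}F_{ac}F_{bd}+2K^{cd}\big(\partial_cK^{ab}\big)F_{ad}F_b-K^{ab}\big(\partial_bK^{cd}\big)F_aF_{cd}+\big(\cL K^{ab}\big)F_aF_b .
\]
The first term equals $\sum_{k,l}\gamma_k\gamma_l|\widehat F_{k,l}|^2$.

Put $u(x):=\sum_aF_aK(x-\theta_a)=\sum_n\gamma_n\widehat F_{-n}\ee^{\ii nx}$. The two middle terms add up to $\sum_{a,b}F_{ab}V(\theta_a,\theta_b)$, where
\[
V(x,y)=2K(x-y)u'(x)-2K'(x-y)u(x)-2\sum_cF_cK'(x-\theta_c)K(y-\theta_c).
\]
The Fourier series of $V$ converges absolutely. With $n=k+l$, its coefficient of $\ee^{\ii kx+\ii ly}$ is
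\[
2\ii\widehat F_{-n}\big\{(n+l)\gamma_n\gamma_l-k\gamma_k\gamma_l\big\}.
\]
We may symmetrise this in $k$ and $l$, because $\widehat F_{k,l}=\widehat F_{l,k}$.

The last term equals $\sum_{a,b}F_aF_b\,r(\theta_a-\theta_b)$, where $r:=(K(0)-K)K''$ and $r(0):=0$. The function $r$ is $C^1$, so its Fourier coefficients $r_n$ are absolutely summable.

Altogether $\Gamma_2(F)=\sum_{n\in\mathbb{Z}}G_n$, with
\[
G_n=\sum_{k+l=n}\Big\{\gamma_k\gamma_l\big|\widehat F_{k,l}\big|^2+\beta_{k,l}\operatorname{Re}\big(\ii\widehat F_{k,l}\widehat F_{-n}\big)\Big\}+r_n\big|\widehat F_n\big|^2 .
\]
For fixed $n$ we put $\alpha_k:=(n+k)\gamma_n\gamma_k$, so that $\sum_k\alpha_k=n\gamma_nK(0)$. The coefficients are then
\[
\beta_{k,l}=\alpha_k+\alpha_l-n\gamma_k\gamma_l,\qquad
r_n=\frac12\sum_{k+l=n}\big(k^2+l^2\big)\gamma_k\gamma_l-n\sum_k\alpha_k .
\]
We have $G_{-n}=G_n$, and $G_n\geqslant0$ for $|n|\leqslant1$ by~\eqref{inv}. It remains to show that $G_n\geqslant-\frac{13}{6}\gamma_n|\widehat F_n|^2$ for $n\geqslant2$.

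By~\eqref{inv}, a pair with $|l|\leqslant1$ contributes $l\alpha_{n-l}|\widehat F_n|^2$, and symmetrically for $|k|\leqslant1$. The only pair of both kinds is $(1,1)$, which contributes zero. For all other pairs we complete the square. This gives $G_n\geqslant\rho_n|\widehat F_n|^2$, where
\begin{equation}\label{rho}
\rho_n=2(\alpha_{n-1}-\alpha_{n+1})-n\sum_k\alpha_k+\sum_{\substack{k+l=n\\|k|,|l|\geqslant2}}T_{k,l},
\qquad T_{k,l}:=\frac{k^2+l^2}{2}\gamma_k\gamma_l-\frac{\beta_{k,l}^2}{4\gamma_k\gamma_l}.
\end{equation}
To evaluate $T_{k,l}$ we use the cocycle identity of the Virasoro algebra,
\[
(n+k)\big(l^3-l\big)-(n+l)\big(k^3-k\big)=(l-k)\big(n^3-n\big),\qquad k+l=n .
\]
There are two cases.

(1) If $k\leqslant-2$, the identity reads $\alpha_k+\alpha_l=(l-k)\gamma_k\gamma_l$. Hence $\beta_{k,l}=-2k\gamma_k\gamma_l$, and
\[
T_{k,l}=\frac{l^2-k^2}{2}\gamma_k\gamma_l=\frac n2(\alpha_k+\alpha_l).
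\]
By symmetry, the last expression is also the value of $T_{k,l}$ for $l\leqslant-2$.

(2) If $k,l\geqslant2$, it reads $\alpha_k-\alpha_l=(l-k)\gamma_k\gamma_l$. Hence $\beta_{k,l}/2=\alpha_k-l\gamma_k\gamma_l=\alpha_l-k\gamma_k\gamma_l$. Multiplying these two expressions, we get
\[
T_{k,l}=\frac{(l-k)^2}{2}\gamma_k\gamma_l+k\alpha_k+l\alpha_l-\frac{\alpha_k\alpha_l}{\gamma_k\gamma_l}
=\frac n2(\alpha_k+\alpha_l)-\gamma_n^2(n+k)(n+l).
\]

The terms $\frac n2(\alpha_k+\alpha_l)$ sum to $n\sum_k\alpha_k-n(\alpha_{n-1}+\alpha_n+\alpha_{n+1})$. The infinite sums in~\eqref{rho} therefore cancel, and
\[
\rho_n=-(n+2)\alpha_{n+1}-n\alpha_n-(n-2)\alpha_{n-1}-\gamma_n^2\sum_{k=2}^{n-2}(n+k)(2n-k).
\]
The first three terms are the values of $-\gamma_n^2(n+k)(2n-k)$ at $k=-1,0,1$, except that the third is absent when $n=2$. So for every $n\geqslant2$,
\[
\rho_n=-\gamma_n^2\sum_{k=-1}^{n-2}(n+k)(2n-k)=-\gamma_n^2\cdot\frac{13}{6}\big(n^3-n\big)=-\frac{13}{6}\gamma_n .
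\]
This proves the theorem.

\subsection{Proof of Proposition~\ref{cov}}\label{app:cov}

\noindent{\it Step 1. Deterministic bounds.}
Let $h$ be any increasing homeomorphism of $\R$, and put
\[
\psi_I:=\frac{1_{hI^+}}{|hI^+|}-\frac{1_{hI^-}}{|hI^-|}.
\]
The derivative of $s_I$ at $h$ along a vector field $v$ is $\int\psi_Iv'$. Since $\int\psi_I=0$, formula~\eqref{line} gives
\begin{equation}\label{log}
\Gamma(s_I,s_J)(h)=-2\iint\psi_I(y)\psi_J(x)\log|x-y|\,\dd x\,\dd y .
\end{equation}
The function $\psi_I$ has a primitive which is supported in $hI$ and bounded by $1$. Integrating by parts in both variables, we get
\begin{equation}\label{far}
|\Gamma(s_I,s_J)(h)|\leqslant2\Li(hI\times hJ)\qquad\text{if } I\cap J=\varnothing .
\end{equation}

Next, suppose that $|J|\leqslant|I|/16$. Let $U$ be the open interval of length $|I|/4$ concentric with $J$. Let $B$ be the box of geodesics from $J$ to the complement of $U$ in $\R\cup\{\infty\}$. We claim that, with an absolute constant $C$,
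\begin{equation}\label{near}
|\Gamma(s_I,s_J)(h)|\leqslant C\big(1+|s_I(h)|+|s_J(h)|\big)\Li(hB)^{3/4}.
\end{equation}
If $\Li(hB)>1$, this follows from the Cauchy--Schwarz inequality and Proposition~\ref{basic}(iii). Assume that $\Li(hB)\leqslant1$, and let $\delta$ be the distance from $hJ$ to the complement of $hU$. Then $\Li(hB)\geqslant\log(1+|hJ|/\delta)$, so $|hJ|/\delta\leqslant2\Li(hB)$.

Let $P$ be either of the intervals $hI^\pm$. As $|I^\pm|>|U|$, one endpoint of $P$ lies at distance at least $\delta$ from $hJ$. Treating the cases $|P|\leqslant\delta/2$ and $|P|>\delta/2$ separately, we find
\[
\frac1{|P|}\int_P|x-y|^{-3/4}\dd y\leqslant C\delta^{-3/4},\qquad x\in hJ .
\]
Moreover,
\[
\big|\log|x-y|-\log|x'-y|\big|\leqslant\tfrac43|x-x'|^{3/4}\big(|x-y|^{-3/4}+|x'-y|^{-3/4}\big).
\]
So the function $x\mapsto|P|^{-1}\int_P\log|x-y|\,\dd y$ oscillates by at most $C(|hJ|/\delta)^{3/4}$ on $hJ$. Since $\psi_J$ is a difference of two probability densities on $hJ$, \eqref{near} follows from~\eqref{log}.

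\medskip\noindent{\it Step 2. Bounds on the entries.}
From now on the constants depend on $\sup_I|s_I(\varphi)|$. Any two adjacent dyadic intervals of equal length are the halves of some $I\in\cD$, so their images under $\varphi$ have comparable lengths. Thus $\dd\varphi$ is a doubling measure, that is, $\varphi$ is quasisymmetric. In particular there is $\varepsilon>0$ such that
\begin{equation}\label{doubling}
|\varphi P|\leqslant C\big(|P|/|P'|\big)^{\varepsilon}|\varphi P'|\qquad\text{for intervals } P\subset P' .
\end{equation}
Put $\lambda_I:=|\varphi I|$. Call a pair $I,J$ {\it far} if $\operatorname{dist}(I,J)\geqslant\max(|I|,|J|)$, and {\it near} otherwise. By Proposition~\ref{mart},
\[
\E\,\Li(h_uB)=\ee^u\Li(\varphi B)\quad\text{for every box }B,\qquad\|s_I(h_u)\|_{4}\leqslant C\ee^u .
\]
For far pairs, \eqref{far} therefore gives $Q_{IJ}\leqslant2\Li(\varphi I\times\varphi J)$. For near pairs we claim that
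\begin{equation}\label{nearQ}
Q_{IJ}\leqslant C(\lambda_J/\lambda_I)^{3/4}\qquad\text{if } |J|\leqslant|I| .
\end{equation}
If $|J|>|I|/16$, then $\lambda_J$ and $\lambda_I$ are comparable, and $Q_{IJ}\leqslant C$ by Proposition~\ref{basic}(iii). If $|J|\leqslant|I|/16$, then~\eqref{near} and H\"older's inequality give
\[
Q_{IJ}\leqslant C\,\Li(\varphi B)^{3/4}\int_0^\infty\ee^{-2u}\,\ee^{u}\,\ee^{3u/4}\,\dd u ,
\]
and the integral is finite. Both components of $U\setminus J$ have length comparable to $|I|$ and lie within distance $2|I|$ of $I$. By doubling, their images have length at least $\lambda_I/C$. Hence $\Li(\varphi B)\leqslant C\lambda_J/\lambda_I$, which proves~\eqref{nearQ}.

\medskip\noindent{\it Step 3. Schur's test.}
As $Q$ is symmetric with non-negative entries, it is enough to prove
\begin{equation}\label{Schur}
\sum_JQ_{IJ}\lambda_J^{1/2}\leqslant C\lambda_I^{1/2}.
\end{equation}
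We split the sum into three parts. Below, $5I$ is the interval concentric with $I$ and five times as long.

(a) The near intervals $J$ with $|J|=2^{-m}|I|$, $m\geqslant0$, lie in $5I$ and have bounded overlap. Hence $\sum\lambda_J\leqslant C\lambda_I$, while $\lambda_J\leqslant C2^{-\varepsilon m}\lambda_I$ by~\eqref{doubling}. By~\eqref{nearQ} they contribute at most
\[
C\lambda_I^{1/2}\sum_J(\lambda_J/\lambda_I)^{5/4}\leqslant C2^{-\varepsilon m/4}\lambda_I^{1/2}.
\]

(b) There are boundedly many near intervals $J$ with $|J|=2^m|I|$, $m\geqslant1$, and $I\subset5J$ for each of them. Each contributes at most $C\lambda_I^{1/2}(\lambda_I/\lambda_J)^{1/4}\leqslant C2^{-\varepsilon m/4}\lambda_I^{1/2}$.

(c) For a far pair, doubling gives $\max(\lambda_I,\lambda_J)\leqslant C|x-y|$ whenever $x\in\varphi I$ and $y\in\varphi J$. For given $y$ and $R$, we have
\[
\sum_{J\colon y\in\varphi J,\ \lambda_J\leqslant R}\lambda_J^{1/2}\leqslant CR^{1/2}.
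\]
Indeed, there are at most three such intervals of each length, and~\eqref{doubling} compares them with a longest one. So the far intervals contribute at most
\[
C\int_{\varphi I}\dd x\int_{|x-y|\geqslant\lambda_I/C}|x-y|^{-3/2}\,\dd y\leqslant C\lambda_I^{1/2}.
\]

Summing (a) and (b) over $m$ and adding (c) gives~\eqref{Schur}.

\subsection{Proof of Proposition~\ref{crit}}\label{app:crit}

Write $s_I=s_I(\varphi)$. These numbers are bounded, so $\varphi$ is quasisymmetric, as in Step~2 above. There is also $\vartheta<1$ such that $|\varphi I^\pm|\leqslant\vartheta|\varphi I|$ for all $I\in\cD$.

Let $\cD_m(I)\subset\cD$ consist of the $2^m$ intervals obtained by bisecting $I$ repeatedly, $m$ times. Let $\varphi_m$ be the piecewise affine function on $I$ which interpolates $\varphi$ at their endpoints. On $J\in\cD_m(I)$ we have
\[
|\varphi_{m+1}-\varphi_m|\leqslant\tfrac12\big||\varphi J^+|-|\varphi J^-|\big|\leqslant|s_J|\,|\varphi J|\leqslant\vartheta^m|s_J|\,|\varphi I| .
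\]
Consequently
\[
\omega_I:=\frac{\sup_I|\varphi-\varphi_0|}{|\varphi I|}\leqslant\sum_{m=0}^\infty\vartheta^m\Big(\sum_{J\in\cD_m(I)}s_J^2\Big)^{1/2}.
\]
For fixed $m$, each $J$ belongs to $\cD_m(I)$ for at most two intervals $I$. Minkowski's inequality then gives $\sum_I\omega_I^2<\infty$.

Consider the Beurling--Ahlfors extension~\cite{BA},
\[
H(x+\ii y):=\tfrac12(A_++A_-)+\ii(A_+-A_-),\qquad A_\pm:=\int_0^1\varphi(x\pm\tau y)\,\dd\tau .
\]
It is a $C^1$ quasiconformal self-map of the upper half-plane with boundary values $\varphi$. It depends linearly on $\varphi$, and is holomorphic when $\varphi$ is affine. Its first derivatives at $x+\ii y$ are bounded by $Cy^{-1}\sup_{[x-y,x+y]}|\varphi|$.

For $I=[(k-1)2^{-j},(k+1)2^{-j}]$, let
\[
R_I:=\big\{x+\ii y\colon|x-k2^{-j}|\leqslant2^{-j-1},\ 2^{-j-2}<y\leqslant2^{-j-1}\big\}.
\]
These rectangles cover the half-plane, and each has hyperbolic area $2$. For $x+\ii y\in R_I$, the interval $[x-y,x+y]$ lies in $I$ and contains a member of $\cD_3(I)$. Applying the derivative bound to $\varphi-\varphi_0$, we get $|\bar\partial H|\leqslant C\omega_I|\varphi I|/y$. On the other hand,
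\[
|\partial H|\geqslant\tfrac12|\partial_xH|\geqslant\frac{\varphi(x+y)-\varphi(x-y)}{4y}\geqslant\frac{(1-\vartheta)^3|\varphi I|}{4y}.
\]
So the Beltrami coefficient of $H$ is bounded by $C\omega_I$ on $R_I$. It is therefore square integrable for the hyperbolic area, and $\varphi\in\WP$.

\end{document}
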